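# An optimal unrestricted fast Johnson–Lindenstrauss transform, via fast simulation of Haar rotations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a random $n\times n$ orthogonal matrix $U$ that can be applied to a vector in $O(n\log n)$ operations and has the following property. For every unit vector $x$, the law of $Ux$ has density between $1-1/n$ and $1+1/n$ with respect to the uniform measure on the sphere. The analogous statement holds jointly for any fixed number of vectors. Since the error is multiplicative, arbitrarily small failure probabilities transfer from Haar rotations to $U$.

In particular, any $N$ points can be embedded with distortion $1+\varepsilon$ into dimension $O(\varepsilon^{-2}\log N)$ in time $O(n\log n)$ per point, with no restriction on $N$ or $\varepsilon$. This answers a question of Ailon and Liberty. It was previously known only for $\log N$ up to about $\sqrt n$. We also obtain restricted isometries with $O(s\log(en/s))$ rows and $O(n\log n)$ multiplication time at every sparsity $s$.

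## 1. Introduction

### 1.1 The problem and previous results

The Johnson–Lindenstrauss (JL) lemma [JL] embeds $N$ points of $\mathbb R^n$ into dimension $m=O(\varepsilon^{-2}\log N)$ with distortion $1+\varepsilon$. The original proof applies a uniformly random rotation and keeps $m$ coordinates, which costs $O(mn)$ operations per point. Ailon and Liberty [AL10] pose the problem of achieving the same dimension in time $O(n\log n)$ for all parameters. Known results give up either the range of $N$ or the dimension.

**Optimal dimension, restricted range.** Ailon and Chazelle [AC] obtained time $O(n\log n+\varepsilon^{-2}\log^3N)$; see also [FHL]. Ailon and Liberty [AL09] obtained time $O(n\log m)$ for $m\le n^{1/2-\gamma}$. Jain, Pillai, Sah, Sawhney and Smith [JPSSS] obtained time
$$O(n\log n+\varepsilon^{-2}\log^2N\cdot\operatorname{polylog}n);$$
see also [BK, Ch]. None of these bounds is $O(n\log n)$ once $\log N$ is much larger than $\sqrt n$. Fast restricted isometries with the optimal number of rows have the same square-root limitation [AR, JPSSS].

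**Full range, extra logarithms.** Ailon and Liberty [AL10] obtained time $O(n\log n)$ with $m=O(\varepsilon^{-4}\log N\log^4n)$. Krahmer and Ward [KW] replaced $\varepsilon^{-4}$ by $\varepsilon^{-2}$, using a general reduction to the restricted isometry property (RIP). The logarithms were later reduced in [NPW, HR] and elsewhere.

Most recently, Burstein, Iosevich and Krause [BIK] showed that $C_\varepsilon s\log(2s)\log(2en/s)$ random Hadamard rows give RIP of order $s$. This matches a lower bound for that ensemble [BLLMR], so it cannot give optimal restricted isometries. For general sets, the bounds in [ORS, SX] also lose logarithmic factors.

**Simulating a Haar rotation.** Kac's walk mixes on the sphere in total variation in $O(n\log n)$ steps [PS]; see [PSV] for low-degree polynomial tests. This additive guarantee cannot be made multiplicative for that walk, because a given coordinate remains untouched with probability $n^{-O(1)}$.

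### 1.2 Results

A *gate* is an orthogonal matrix that acts as the identity outside two coordinates. The *cost* of an orthogonal matrix is the number of gates in a given factorization of it. Let
$$\mathrm{St}(n,k)=\{X\in\mathbb R^{n\times k}:X^TX=I_k\},$$
and let $\sigma$ be its rotation-invariant probability measure. Thus $\mathrm{St}(n,1)=S^{n-1}$.

**Theorem 1.** *For every $k\ge1$ there is a constant $C_k$ with the following property. For all $n\ge\max(k,2)$ and $0<\eta<1$, there is a random $U\in O(n)$, always of cost at most $C_k\,n\log(n/\eta)$, such that*
$$(1-\eta)\,\sigma(E)\le \mathbb P(UX\in E)\le(1+\eta)\,\sigma(E)\tag{1}$$
*for every $X\in \mathrm{St}(n,k)$ and every Borel set $E\subseteq\mathrm{St}(n,k)$.*

*Conversely, any $U$ satisfying (1) has expected cost at least $\frac12n\log_2(n/6)$.*

**Sampling.** The distribution of $U$ depends on a bounded number of fixed matrices. These are chosen once, independently of the data, by a polynomial-time randomized set-up that succeeds with probability at least $0.99$. They play the role of the fixed RIP matrix in [AL10, KW]. After a successful set-up, (1) holds for all $X$ and $E$, and $U$ can be sampled in polynomial time. We count real arithmetic operations.

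In the two corollaries, $U$ is given by Theorem 1 with $k=2$ and $\eta=1/2$. For $m\le n$, let $A$ consist of the first $m$ rows of $\sqrt{n/m}\,U$. Both $A$ and $A^T$ can be applied in $O(n\log n)$ operations, with an absolute implied constant.

**Corollary 2 (optimal fast JL).** *For all $m\le n$, $0<\varepsilon<1$ and $x\in S^{n-1}$,*
$$\mathbb P\big(\big||Ax|^2-1\big|>\varepsilon\big)\le3\exp\big(-m(\varepsilon^2/4-\varepsilon^3/6)\big).$$
*Hence $m=O(\min\{n,\varepsilon^{-2}\log(N/\delta)\})$ suffices to preserve all distances among any $N$ points within $1\pm\varepsilon$, with probability at least $1-\delta$.*

For a single vector this gives $m=(4+o(1))\varepsilon^{-2}\log(1/\delta)$ as $\varepsilon,\delta\to0$. In large ambient dimension the constant $4$ is optimal even for dense matrices [BGK]. Using [AL09] when $m\le n^{1/3}$, we also get dimension $m=O(\varepsilon^{-2}\log N)$ in time $O(n\log m)$ for all parameters.

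Let $w(T)=\mathbb E\sup_{x\in T}\langle g,x\rangle$ denote the Gaussian width of $T$.

**Corollary 3 (arbitrary sets).** *Let $T\subseteq S^{n-1}$, let $f:\mathbb R^n\to\mathbb R$ be $L$-Lipschitz, and let $0<\delta<1$. Each of the following holds with probability at least $1-\delta$:*
$$\sup_{x\in T}\Big|f(Ux)-\int_{S^{n-1}} f\,d\sigma\Big|\le CL\,\frac{w(T)+\sqrt{\log(2/\delta)}}{\sqrt n},$$
$$\sup_{x\in T}\big||Ax|-1\big|\le C\,\frac{w(T)+\sqrt{\log(2/\delta)}}{\sqrt m}.$$

Thus $A$ has RIP of order $s$ and distortion $\varepsilon$ with $m=O(\varepsilon^{-2}s\log(en/s))$ rows, for every $s$. It embeds a given $d$-dimensional subspace with $m=O(\varepsilon^{-2}(d+\log(1/\delta)))$ rows. Taking $f=\|\cdot\|_1$ gives a $(1+\varepsilon)$-embedding of $\ell_2^d$ into $\ell_1^n$, with $n=O(d/\varepsilon^2)$, that can be applied in time $O(n\log n)$.

Theorem 1 also applies to discontinuous functions. For instance, any hash function $x\mapsto h(Ux)$, such as the cross-polytope hash of [AILRS], has collision probabilities within a factor $1\pm\eta$ of those obtained with a Haar rotation.

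### 1.3 Outline

We show that averaging over $U$ contracts harmonic polynomials of each degree $\ell$ by a power of the dimension of the space of degree-$\ell$ polynomials. This implies (1). Contraction factors are submultiplicative and never exceed one, so different factors of $U$ can handle different ranges of $\ell$.

* For $\ell\le cn$, random signed permutations turn a bound on small submatrices into the required contraction (Section 3).
* We construct fast matrices with such bounds up to linear size (Section 4).
* For $\ell\ge cn$, we use small random plane rotations and deform their angles into the complex plane (Section 5).

Several ideas have precedents. Passing from spectral bounds to relative error is standard for unitary designs [BHH]. Random signed permutations are used for related purposes in [MPSY, Ch]. Section 4 adapts the comparison behind Chevet's inequality, and its inner and outer matrices follow the coding analogy used in [GLR]. Section 5 is inspired by the Kempf–Ness principle that a nonzero moment map allows the complexified group to shorten a vector [KN].

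## 2. Preliminaries

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_F$ for the Frobenius norm. The orthogonal projection onto a subspace or a set of coordinates $S$ is $P_S$. For a random variable $\xi$, we write $\|\xi\|_q=(\mathbb E|\xi|^q)^{1/q}$ and $\|\xi\|_{\psi_2}=\sup_{q\ge1}\|\xi\|_q/\sqrt q$. The letter $C$ denotes absolute constants.

The normalized Walsh–Hadamard matrix $H_n$ has cost $O(n\log n)$. A signed permutation has cost at most $2n$. Every matrix in $O(b)$ has a factorization of cost at most $b^2$.

### 2.1 Standard tools

Tools (T1)–(T3) can be found in [V, Chapters 4, 5, 8].

**(T1) Nets.** The sphere $S^{q-1}$ has a $\frac14$-net of size at most $9^q$. The norm of a matrix is at most twice the maximum of its bilinear form over such nets. For a symmetric matrix, the absolute value of the quadratic form may be used instead. Consequently, if $\dim L,\dim L'\le q$ and $V$ is a random matrix, then
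$$\big\|\,\|P_{L'}VP_L\|\,\big\|_q\le162\sup_{|x|=|y|=1}\|\langle Vx,y\rangle\|_q .$$

**(T2) Lévy's inequality.** An $L$-Lipschitz function of mean zero on $S^{n-1}$ has $\psi_2$-norm at most $CL/\sqrt n$.

**(T3) Talagrand's comparison theorem.** Let $(G_t)$ be a centered Gaussian process, and suppose $\|Z_t-Z_{t'}\|_{\psi_2}\le K\|G_t-G_{t'}\|_2$ for all $t,t'$. If $(Z_t)$ is centered, then $\mathbb E\sup Z_t\le CK\,\mathbb E\sup G_t$. Centered or not, with probability at least $1-2e^{-u^2}$,
$$\sup_{t,t'}|Z_t-Z_{t'}|\le CK\Big(\mathbb E\sup_t G_t+u\sup_{t,t'}\|G_t-G_{t'}\|_2\Big).$$

**(T4) The Rudelson–Vershynin lemma** ([RV]; Lemma 3.5 of the conference version). Let $x_1,\dots,x_n\in\mathbb R^n$ have entries bounded by $\sqrt2$ in absolute value. Let $\xi_i$ be independent random signs, and let $2\le r\le n$. Then
$$\mathbb E\max_{|S|\le r}\Big\|\sum_i\xi_iP_Sx_ix_i^TP_S\Big\|\le C\sqrt r\,\log^2n\,\max_{|S|\le r}\Big\|\sum_iP_Sx_ix_i^TP_S\Big\|^{1/2}.$$

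### 2.2 Reduction to harmonic polynomials

Fix $k$. Let $\mathcal P_\ell$ be the space of real homogeneous polynomials of degree $\ell$ in the entries of $X\in\mathbb R^{n\times k}$. Its dimension is
$$D_\ell=\binom{nk+\ell-1}{\ell}.$$
For $nk\ge3$, summing the identity $D_\ell^{-1}=(nk-1)\int_0^1u^\ell(1-u)^{nk-2}\,du$ gives
$$\sum_{\ell\ge1}D_\ell^{-1}=\frac1{nk-2}\le1.\tag{2}$$

Equip $\mathcal P_\ell$ with the Fischer inner product $\langle f,g\rangle=f(\partial)g$. The monomials $m_\alpha=X^\alpha/\sqrt{\alpha!}$, with $\alpha\in\mathbb N^{n\times k}$ and $|\alpha|=\ell$, form an orthonormal basis. Orthogonal substitutions are isometries. By the singular value decomposition, it follows that
$$f\mapsto f(BX)\text{ has norm at most }\|B\|^\ell\text{ on }\mathcal P_\ell.\tag{3}$$

For $1\le a\le a'\le k$, put
$$r_{aa'}=\sum_iX_{ia}X_{ia'},\qquad\Delta_{aa'}=\sum_i\partial_{ia}\partial_{ia'}.$$
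Let $\mathcal H_\ell\subseteq\mathcal P_\ell$ be the common kernel of the operators $\Delta_{aa'}$. Since $\Delta_{aa'}$ is adjoint to multiplication by $r_{aa'}$,
$$\mathcal H_\ell^\perp=\sum_{a\le a'}r_{aa'}\mathcal P_{\ell-2}.\tag{4}$$

For a random $U\in O(n)$, define $(\mathcal A_Uf)(X)=\mathbb Ef(UX)$. This operator preserves $\mathcal H_\ell$, and we let $\lambda_\ell(U)$ be its norm there. We have $\mathcal A_U^*=\mathcal A_{U^T}$. For independent $U$ and $V$,
$$\lambda_\ell(U)\le1,\qquad\lambda_\ell(UV)\le\lambda_\ell(U)\lambda_\ell(V).\tag{5}$$

**Lemma 4.** *For every polynomial $F$ of degree at most $d$ and every $X\in\mathrm{St}(n,k)$,*
$$\Big|\mathbb EF(UX)-\int F\,d\sigma\Big|\le\Big(\sum_{1\le\ell\le d}D_\ell\lambda_\ell(U)\Big)\int|F|\,d\sigma .$$

*Proof.* In $L^2(\sigma)$, let $\mathcal E_\ell$ be the orthogonal complement of the polynomials of degree less than $\ell$ within those of degree at most $\ell$. Restriction followed by projection maps $\mathcal P_\ell$ onto $\mathcal E_\ell$ and commutes with $O(n)$. This map kills the space (4), because each $r_{aa'}$ is constant on $\mathrm{St}(n,k)$. It therefore maps $\mathcal H_\ell$ onto $\mathcal E_\ell$.

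The polar decomposition of its adjoint gives an isometric embedding $\mathcal E_\ell\to\mathcal H_\ell$ that commutes with $O(n)$. Hence $\dim\mathcal E_\ell\le D_\ell$, and $\mathcal A_U$ has norm at most $\lambda_\ell(U)$ on $\mathcal E_\ell$.

If $(h_i)$ is an orthonormal basis of $\mathcal E_\ell$, then $\sum_ih_i^2$ is rotation invariant, so it equals $\dim\mathcal E_\ell$ everywhere. Thus $\|h\|_\infty\le\sqrt{D_\ell}\,\|h\|_2$ for $h\in\mathcal E_\ell$.

Let $F_\ell$ be the component of $F$ in $\mathcal E_\ell$. From $\|F_\ell\|_2^2=\int FF_\ell\,d\sigma\le\|F\|_1\|F_\ell\|_\infty$ we get $\|F_\ell\|_2\le\sqrt{D_\ell}\,\|F\|_1$. Therefore $\|\mathcal A_UF_\ell\|_\infty\le D_\ell\lambda_\ell(U)\|F\|_1$. Sum over $1\le\ell\le d$. ∎

Call $U$ **$(k,d)$-mixing** if, for this value of $k$, we have $\lambda_\ell(U)\le D_\ell^{-2}$ for all $1\le\ell\le d$. By (2) and Lemma 4, a $(1,d)$-mixing matrix in dimension $n\ge3$ satisfies
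$$\mathbb EF(Ux)\le2\int F\,d\sigma\tag{6}$$
for all unit vectors $x$ and all nonnegative polynomials $F$ of degree at most $d$. For even $q$, the $q$th moment of a coordinate on the sphere is at most $(q/n)^{q/2}$. So for unit vectors $x,y$,
$$\|\langle Ux,y\rangle\|_q\le2\sqrt{q/n}\qquad\text{for even }q\le d.\tag{7}$$

Our goal is a $(k,\infty)$-mixing matrix of cost $O_k(n\log n)$.

## 3. Low degrees

A general unit vector in $\mathcal P_\ell$ can have coefficient $\ell_1$-norm as large as $\sqrt{D_\ell}$, which is roughly $(n/\ell)^{\ell/2}$. For symmetric harmonic polynomials the exponent is four times smaller.

**Lemma 5.** *Let $1\le\ell\le n$. If $f=\sum_\alpha f_\alpha m_\alpha\in\mathcal H_\ell$ is invariant under signed permutations of the rows of $X$, then*
$$\sum_\alpha|f_\alpha|\le C_k^\ell\,(n/\ell)^{\ell/8}\,\|f\|.$$

*Proof.* By sign invariance, $f_\alpha=0$ unless every row of $\alpha$ has even sum. We may therefore assume that $\ell$ is even. Let $r(\alpha)$ be the number of nonzero rows of $\alpha$, and let $j(\alpha)$ be the number of rows with sum $2$. If $f_\alpha\ne0$, then $2j(\alpha)+4(r(\alpha)-j(\alpha))\le\ell$, that is,
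$$j(\alpha)\ge2r(\alpha)-\ell/2.\tag{8}$$
Put $L_r=\sum_{r(\alpha)=r}|f_\alpha|$.

Fix $a\le a'$ and $\beta$ with $|\beta|=\ell-2$, and write $\alpha^i=\beta+e_{ia}+e_{ia'}$. The coefficient of $m_\beta$ in $\Delta_{aa'}f=0$ gives
$$\sum_{i=1}^n\sqrt{\alpha^i!/\beta!}\;f_{\alpha^i}=0.$$
The weights satisfy $1\le\alpha^i!/\beta!\le\alpha^i_{ia}\alpha^i_{ia'}$. By permutation invariance, all the terms for which the row $\beta_i$ is zero are equal, so there is no cancellation among them. Hence
$$\sum_{i:\,\beta_i=0}|f_{\alpha^i}|\le\sum_{i:\,\beta_i\ne0}\sqrt{\alpha^i_{ia}\alpha^i_{ia'}}\;|f_{\alpha^i}|.$$

Sum this over all $a\le a'$ and all $\beta$ with $r(\beta)=r-1$. On the left, each $\alpha$ with $r(\alpha)=r$ occurs exactly $j(\alpha)$ times. On the right, only indices $\alpha$ with $r(\alpha)=r-1$ occur, each with total weight at most
$$\sum_i\Big(\sum_a\sqrt{\alpha_{ia}}\Big)^2\le k\ell.$$
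By (8),
$$(2r-\ell/2)L_r\le k\ell\,L_{r-1}.$$

Let $r_0=\lfloor\ell/4\rfloor$. For $t\ge1$ we have $2(r_0+t)-\ell/2\ge t$, so $L_{r_0+t}\le L_{r_0}(k\ell)^t/t!$. Therefore
$$\sum_rL_r\le e^{k\ell}\sum_{r\le r_0}L_r.$$
The number of indices $\alpha$ with $r(\alpha)\le r_0$ is at most
$$\binom n{r_0}2^{kr_0+\ell}\le(4en/\ell)^{\ell/4}\,2^{(k+1)\ell}.$$
The Cauchy–Schwarz inequality completes the proof. ∎

Let $V$ be a fixed or random orthogonal matrix. Let $\Pi,\Pi'$ be uniform signed permutations, independent of each other and of $V$. We write $V^\sharp$ for the product of $96$ independent copies of $\Pi V\Pi'$.

**Proposition 6.** *For every $k$ and $K\ge1$ there is $c=c(k,K)>0$ with the following property. If $1\le\ell\le cn$ and*
$$\max_{|S|,|T|\le\ell}\big\|\,\|P_SVP_T\|\,\big\|_\ell\le K(\ell/n)^{1/3},\tag{9}$$
*then $\lambda_\ell(V^\sharp)\le D_\ell^{-2}$.*

*Proof.* The operator $\mathcal A_\Pi$ is the orthogonal projection onto the invariant polynomials. So $\lambda_\ell(\Pi V\Pi')$ is the supremum of $\langle\mathcal A_Vf,g\rangle$ over invariant $f,g\in\mathcal H_\ell$ of norm at most one.

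Let $S$ and $T$ be the sets of nonzero rows of $\alpha$ and $\beta$. They have size at most $\ell$. By (3),
$$|\langle m_\alpha(VX),m_\beta\rangle|=|\langle m_\alpha(P_SVP_TX),m_\beta\rangle|\le\|P_SVP_T\|^\ell.$$
Expand $f$ and $g$ in monomials, take expectations, and apply Lemma 5 to both. This gives
$$\lambda_\ell(\Pi V\Pi')\le C_k^{2\ell}(n/\ell)^{\ell/4}K^\ell(\ell/n)^{\ell/3}=(C_k^2K)^\ell(\ell/n)^{\ell/12}.$$
For small enough $c$, this is at most $(\ell/n)^{\ell/24}$, and also $D_\ell\le(2ekn/\ell)^\ell\le(n/\ell)^{2\ell}$. Hence $\lambda_\ell(\Pi V\Pi')\le D_\ell^{-1/48}$. Now use (5). ∎

## 4. A fast subgaussian rotation

Call a random $V\in O(n)$ **$K$-subgaussian** if $\mathbb EV=0$ and $\|\langle Vx,y\rangle\|_{\psi_2}\le K/\sqrt n$ for all unit vectors $x,y$. A Haar matrix is $2$-subgaussian. For a fixed matrix $W$, put
$$\theta_W(s)=\max_{|S|,|T|\le s}\|P_SWP_T\|.$$

Tool (T4) will control $\theta_W(s)$ for $s\le n/\operatorname{polylog}n$. The next lemma covers the remaining range.

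**Lemma 7.** *Let $n=qb$ with $q,b\ge\max(2,\log n)$. Let $Q\in O(n)$ be random, with $\|\langle Qx,y\rangle\|_q\le2\sqrt{q/n}$ for all unit vectors $x,y$. Let $B=V_1\oplus\dots\oplus V_q$, where the $V_j\in O(b)$ are $K$-subgaussian and independent of each other and of $Q$. Then, for $q\le s\le n$,*
$$\mathbb E\,\theta_{QBQ^T}(s)\le CK\sqrt{\frac sn\log\frac{en}s}.$$

*Proof.* Put $\Lambda=\log(en/s)$.

**Step 1: subspaces.** We claim that every fixed subspace $L$ of dimension at most $q$ satisfies
$$\mathbb E\max_{|S|\le s}\|P_SQP_L\|\le C\sqrt{s\Lambda/n}.\tag{10}$$

Let $t=\lceil q/\Lambda\rceil$. Then $t\le q\le s$ and $t\Lambda\le q+\Lambda\le3q$. Partition $[n]$ into $\lceil s/t\rceil$ groups of size at most $2nt/s$. Let $\mathcal F$ be the family of sets of size at most $t$ that lie within one group. Then
$$|\mathcal F|\le n(2en/s)^t\le e^{7q}.$$
By (T1),
$$\Big\|\max_{R\in\mathcal F}\|P_RQP_L\|\Big\|_q\le|\mathcal F|^{1/q}\cdot324\sqrt{q/n}\le C\sqrt{q/n}.$$
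Every $S$ with $|S|\le s$ is a disjoint union of at most $s/t+\lceil s/t\rceil\le3s\Lambda/q$ members of $\mathcal F$. Hence
$$\|P_SQP_L\|^2\le\frac{3s\Lambda}q\max_{R\in\mathcal F}\|P_RQP_L\|^2,$$
which proves (10).

**Step 2: Gaussian comparison.** Condition on $Q$. Let $\Sigma$ be the image under $Q^T$ of the set of $s$-sparse unit vectors. Write $x_j\in\mathbb R^b$ for the blocks of a vector $x$. Then
$$\theta_{QBQ^T}(s)=\sup_{x,y\in\Sigma}Z_{x,y},\qquad Z_{x,y}=\sum_j\langle V_jx_j,y_j\rangle.$$

The matrix $M_j=y_jx_j^T-y_j'x_j'^{\,T}$ has rank at most two. Its singular value decomposition gives $\|\operatorname{tr}(M_j^TV_j)\|_{\psi_2}\le K\sqrt{2/b}\,\|M_j\|_F$. These variables are independent and centered, so
$$\|Z_{x,y}-Z_{x',y'}\|_{\psi_2}^2\le\frac{CK^2}b\sum_j\|M_j\|_F^2.$$

For $u,v,u',v'\in\mathbb R^b$ we have
$$\|vu^T-v'u'^{\,T}\|_F^2\le\big||v|u-|v'|u'\big|^2+\big||u|v-|u'|v'\big|^2.$$
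To see this, let $r=|u||v|$ and $r'=|u'||v'|$. Let $\alpha$ be the cosine of the angle between $u$ and $u'$, and $\beta$ that between $v$ and $v'$. The right side minus the left side equals $(r-r')^2+2rr'(1-\alpha)(1-\beta)\ge0$.

So (T3) applies, with constant $CK/\sqrt b$, to the Gaussian process
$$G_{x,y}=\sum_j|y_j|\langle g_j,x_j\rangle+\sum_j|x_j|\langle g_j',y_j\rangle.$$
Here $g_j,g_j'$ are independent standard Gaussian vectors in $\mathbb R^b$, independent of $Q$.

The first sum equals $\langle v,x\rangle$, where $v=(|y_j|g_j)_j$. This vector has length at most $\max_j|g_j|$. It lies in the $q$-dimensional space $L_g=\bigoplus_j\mathbb Rg_j$, which does not depend on $x$, $y$ or $Q$. The second sum is treated in the same way. Therefore
$$\mathbb E\,\theta_{QBQ^T}(s)\le\frac{CK}{\sqrt b}\,\mathbb E_g\Big[\max_j|g_j|\cdot\mathbb E_Q\max_{|S|\le s}\|P_SQP_{L_g}\|\Big].$$
Apply (10) and the bound $\mathbb E\max_j|g_j|\le\sqrt b+\sqrt{2\log q}\le C\sqrt b$. ∎

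**Lemma 8.** *Let $n$ be a sufficiently large power of two, and let $b$ be the least power of two with $b\ge\log^{12}n$. Suppose there is a $K$-subgaussian matrix in dimension $b$ of cost at most $\chi b$, where $\chi\ge1$. Then there is a $K'$-subgaussian matrix in dimension $n$ that is a product of $O(1)$ copies of $H_n$ and $O(\chi n)$ gates. Here $K'$ depends only on $K$.*

*Proof.* Put $q=n/b$. In this proof we use $k=1$.

Let $W=H_n^T\Xi H_n$, where $\Xi$ is a diagonal matrix of independent random signs. Apply (T4) to the rows of $\sqrt nH_n$ with $r=2s$. This gives $\mathbb E\theta_W(s)\le C\sqrt{s/n}\,\log^2n$ for $s\le q$. Summing over powers of two,
$$\mathbb E\sum_{s=2^i\le q}(n/s)^{1/3}\theta_W(s)\le Cb^{-1/6}\log^2n\le C.$$
By Markov's inequality and the monotonicity of $\theta_W$, with probability at least $0.999$ we have $\theta_W(s)\le C(s/n)^{1/3}$ for all $s\le q$. **Fix** such a $W$.

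By Proposition 6, $Q=W^\sharp$ is $(1,q)$-mixing when $n$ is large. By (7), it satisfies the hypothesis of Lemma 7. Let $W'=QBQ^T$, where the blocks of $B$ are independent copies of the given matrix. Lemma 7 gives
$$\mathbb E\sum_{q\le s=2^i\le n}(n/s)^{1/3}\theta_{W'}(s)\le CK\sum_{j\ge0}2^{-j/6}\sqrt{j+1}\le CK.$$
So with probability at least $0.999$, we have $\theta_{W'}(s)\le CK(s/n)^{1/3}$ for all $q\le s\le n$. **Fix** such a $W'$.

Let $V=W^\sharp(W')^\sharp$, with fresh independent signed permutations. By Proposition 6 and (5), $V$ is $(1,cn)$-mixing for some $c=c(K)>0$: the first factor handles $\ell\le q$, and the second handles $q\le\ell\le cn$.

For $1\le p\le cn/2$, round $p$ up to an even integer and use (7). This gives $\|\langle Vx,y\rangle\|_p\le\sqrt{8p/n}$. For $p>cn/2$, use $|\langle Vx,y\rangle|\le1\le\sqrt{2p/(cn)}$. The random signs ensure that $\mathbb EV=0$. The number of factors is as stated, since $B$ has cost at most $\chi n$. ∎

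For large $n$, call a matrix **fast** if it is a product of $O(1)$ Walsh–Hadamard transforms, each acting on a subset of the coordinates, and $O(n\log\log n)$ gates. A random matrix is fast if all its realizations are. Fast matrices have cost $O(n\log n)$, and the class is closed under transposition and bounded products.

**Proposition 9.** *In every sufficiently large dimension $n$ there is a fast $C$-subgaussian matrix $V$. Consequently, for every $k$, the fast matrix $U_{\rm low}=V^\sharp$ is $(k,c_kn)$-mixing, where $c_k\in(0,1]$ depends only on $k$.*

*Proof.* First let $n$ be a power of two. We apply Lemma 8 three times, using Haar matrices whenever the dimension is below an absolute threshold.

1. With Haar blocks we may take $\chi=b$. This gives subgaussian matrices of cost $O(n\log^{12}n)$.
2. Using these as blocks gives $\chi=O((\log\log n)^{12})$, and hence cost $O(n\log n)$.
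3. Using those as blocks gives $\chi=O(\log\log n)$, and hence a fast matrix.

After three applications, the subgaussian constant is still absolute.

For general $n$, let $n'\in(n/2,n]$ be a power of two, and cover $[n]$ by two sets $S_1,S_2$ of size $n'$. Let $V_1,V_2$ be independent copies of the matrix for dimension $n'$, with $V_i$ acting on $S_i$ and fixing the other coordinates. Put $V=V_1V_2$. Then $\mathbb EV=P_{S_1^c}P_{S_2^c}=0$, and
$$\langle Vx,y\rangle=\langle V_2P_{S_2}x,V_1^Ty\rangle+\langle V_1P_{S_2^c}x,y\rangle.$$
The first term has $\psi_2$-norm at most $C/\sqrt n$, conditionally on $V_1$. The second obeys the same bound because $S_2^c\subseteq S_1$.

Finally, (T1) shows that $V$ satisfies (9) with an absolute constant for every $\ell\le n$. Apply Proposition 6. ∎

Proposition 9 and (6) already suffice for a fast JL transform of optimal order. The next section proves the pointwise statement (1).

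## 5. High degrees

In this section, $n$ is sufficiently large in terms of $k$.

### 5.1 A norm on the complex null cone

Let $\mathcal N=\{Z\in\mathbb C^{n\times k}:Z^TZ=0\}$, where the transpose involves no conjugation. Let $\mathcal N_1$ be the set of $Z\in\mathcal N$ with $\|Z\|_F=1$. For $f\in\mathcal H_\ell$, put
$$\|f\|_{\mathcal N}=\max_{Z\in\mathcal N_1}|f(Z)|.$$
Real orthogonal matrices preserve $\mathcal N_1$, so no operator $\mathcal A_U$ increases this quantity.

**Lemma 10.** *If $\|\mathcal A_Uf\|_{\mathcal N}\le\zeta\|f\|_{\mathcal N}$ for all $f\in\mathcal H_\ell$, then $\lambda_\ell(U)\le\sqrt\zeta$.*

*Proof.* We first verify the classical fact that the ideal generated over $\mathbb C$ by the polynomials $r_{aa'}$ is radical. For $j\le k(k+1)/2$, change variables to
$$u_{ja}=Z_{2j-1,a}+\mathrm iZ_{2j,a},\qquad v_{ja}=Z_{2j-1,a}-\mathrm iZ_{2j,a}.$$
Then $r_{aa'}$ equals $\frac12\sum_j(u_{ja}v_{ja'}+u_{ja'}v_{ja})$ plus terms in the remaining variables.

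Assign a different index $j=j(a,a')$ to each pair $a\le a'$. Give the corresponding variables $u_{ja}$ and $v_{ja'}$ weight one, and give all other variables weight zero. In a monomial order refining this weight, the leading monomial of $r_{aa'}$ is $u_{ja}v_{ja'}$ with $j=j(a,a')$. These monomials are pairwise coprime, so the $r_{aa'}$ form a Gröbner basis. They are also squarefree, so the initial ideal is radical, and hence so is the ideal itself.

By the Nullstellensatz, any $f\in\mathcal H_\ell$ that vanishes on $\mathcal N$ belongs to this ideal. Taking real parts and homogeneous components shows that $f$ lies in the space (4), so $f=0$. Thus $\|\cdot\|_{\mathcal N}$ is a norm on $\mathcal H_\ell$.

Now let $f\ne0$ be an eigenvector of $\mathcal A_U^*\mathcal A_U$ with eigenvalue $\lambda_\ell(U)^2$. Then
$$\lambda_\ell(U)^2\|f\|_{\mathcal N}=\|\mathcal A_{U^T}\mathcal A_Uf\|_{\mathcal N}\le\|\mathcal A_Uf\|_{\mathcal N}\le\zeta\|f\|_{\mathcal N}.$$
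Divide by $\|f\|_{\mathcal N}$. ∎

### 5.2 One layer of small rotations

For a pair $e=(i,j)$ of rows of $Z$, define
$$\mu_e(Z)=|Z_i|^2+|Z_j|^2,\qquad\omega_e(Z)=2\operatorname{Im}(ZZ^*)_{ij}.$$
Call $e$ **$\gamma$-active** for $Z$ if $|\omega_e(Z)|\ge\gamma/n$ and $\mu_e(Z)\le1/(\gamma n)$.

Given a matching $M$ on $[n]$ and angles $\phi=(\phi_e)_{e\in M}$, let $R_M(\phi)$ rotate each pair $e$ through the angle $\phi_e$.

**Lemma 11.** *For $\gamma,\tau,\rho_0\in(0,1]$ there is $c>0$ with the following property. Let the $\phi_e$ be independent and uniform on $[-\tau,\tau]$. Suppose at least $\gamma n$ pairs of $M$ are $\gamma$-active for $Z\in\mathcal N_1$. If $\rho=\ell/n\ge\rho_0$, then every $h\in\mathcal H_\ell$ satisfies*
$$|\mathbb E\,h(R_M(\phi)Z)|\le(1+c\rho)^{-\gamma n/2}\,\|h\|_{\mathcal N}.$$

*Proof.* The identity $R_M(\phi)^TR_M(\phi)=I$ also holds for complex angles. Hence $R_M(\phi)Z\in\mathcal N$ for complex $\phi$, and by homogeneity
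$$|h(R_M(\phi)Z)|\le\|h\|_{\mathcal N}\,\|R_M(\phi)Z\|_F^\ell.$$

The rotation of $e=(i,j)$ multiplies $(Z_i\pm\mathrm iZ_j)/\sqrt2$ by $e^{\pm\mathrm i\phi_e}$. These two vectors have squared lengths $(\mu_e\pm\omega_e)/2$. Writing $\psi_e=\operatorname{Im}\phi_e$, we obtain
$$\|R_M(\phi)Z\|_F^2=1+\sum_{e\in M}\big[\mu_e(\cosh2\psi_e-1)-\omega_e\sinh2\psi_e\big].$$
Suppose $e$ is active, $\psi_e$ has the sign of $\omega_e$, and $|\psi_e|\le\gamma^2/4$. Then the corresponding term is at most
$$\frac{4\psi_e^2}{\gamma n}-\frac{2\gamma|\psi_e|}n\le-\frac{\gamma|\psi_e|}n.$$

Put $\kappa=\rho_0\gamma^2\tau/4$. The integrand $h(R_M(\phi)Z)$ is entire in each angle. By Cauchy's theorem, for each active $e$ we may replace the interval $[-\tau,\tau]$ by the path
$$t\mapsto t+\mathrm i\,\operatorname{sgn}(\omega_e)\,\kappa(\tau-|t|),\qquad-\tau\le t\le\tau,$$
which has the same endpoints. The other angles remain real. On the product of these paths,
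$$\|R_M(\phi)Z\|_F^\ell\le\prod_{e\text{ active}}\exp(-\gamma\rho|\psi_e|/2).$$

The integral of this bound factorizes. With $u=\gamma\rho\kappa\tau/2$, each active pair contributes
$$\sqrt{1+\kappa^2}\;\frac{1-e^{-u}}u\le\frac{\sqrt{1+\kappa^2}}{1+u/2}\le(1+u/2)^{-1/2}.$$
The first inequality is equivalent to $\tanh(u/2)\le u/2$. The second holds because $\kappa^2\le u/2$. Take $c=\gamma\kappa\tau/4$. ∎

### 5.3 Finding active pairs

We now find a bounded list of fast bases such that every point of $\mathcal N_1$ has many active pairs in at least one of them.

**Lemma 12.** *There are $J$ and $\gamma\in(0,\frac12]$, depending only on $k$, together with fixed fast matrices $W_1,\dots,W_J\in O(n)$ and matchings $M_1,\dots,M_J$, with the following property. For every $Z\in\mathcal N_1$ there is an index $j$ such that at least $2\gamma n$ pairs of $M_j$ are $2\gamma$-active for $W_jZ$.*

*Proof.* Put $p=2k$. Let $b\ge p$ be a large constant, to be chosen in terms of $k$. Take $q=\lfloor n/b\rfloor\ge n/(2b)$ disjoint blocks $S\subseteq[n]$ of size $b$. For $Y\in\mathrm{St}(n,p)$, let $Y_S$ be the submatrix with rows in $S$, and set
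$$\Phi(Y)=\sum_S\Big\|Y_S^TY_S-\frac bnI_p\Big\|.$$

**Step 1: a bounded list that makes $\Phi$ small.** For a unit vector $v$, put
$$\Psi(v)=\sum_S\big||v_S|^2-b/n\big|.$$
This is the maximum of the $2^q$ quadratic polynomials $\sum_S\pm(|v_S|^2-b/n)$. Each of them is $2$-Lipschitz and has mean zero on the sphere.

For large $b$, their $2q$th powers have degree $4q\le c_1n$, with $c_1$ as in Proposition 9. By (6) and (T2),
$$\|\Psi(U_{\rm low}v)\|_{2q}\le(2\cdot2^q)^{1/(2q)}\,C\sqrt{2q/n}\le C/\sqrt b.$$
By (T1), $\Phi(Y)\le2\sum_w\Psi(Yw)$, where $w$ ranges over a $\frac14$-net of $S^{p-1}$. Hence $\|\Phi(U_{\rm low}Y)\|_{2q}\le C9^p/\sqrt b$. Choose $b$ so that this is at most $1/(16e)$. Markov's inequality gives
$$\mathbb P\big(\Phi(U_{\rm low}Y)>1/16\big)\le e^{-2q}\le e^{-n/b}.$$

By Cauchy–Schwarz, $\Phi$ is $2\sqrt p$-Lipschitz on $\mathrm{St}(n,p)$ in the Frobenius norm. By a volume bound, $\mathrm{St}(n,p)$ has a $1/(32\sqrt p)$-net of size at most $e^{C_kn}$. Take $J_0$ independent samples of $U_{\rm low}$, where $J_0$ is large in terms of $k$. A union bound over the net shows that, with probability at least $1-e^{C_kn-J_0n/b}\ge0.999$,
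$$\text{every }Y\in\mathrm{St}(n,p)\text{ satisfies }\Phi(WY)\le1/8\text{ for one of the samples }W.\tag{11}$$
**Fix** such a list of samples.

**Step 2: active pairs.** Let $Z\in\mathcal N_1$. The real and imaginary parts of its columns lie in a $p$-dimensional real subspace. So $Z=YB$, where $Y\in\mathrm{St}(n,p)$ and $B\in\mathbb C^{p\times k}$ satisfies $B^TB=0$ and $\|B\|_F=1$.

The matrix $G=BB^*$ is positive semidefinite, has trace one and has rank at most $k$. Thus $\|G\|_F^2\ge1/k$. Also $G^TG=0$, so $\sum_{i,j}G_{ij}^2=0$. The real and imaginary parts of $G$ therefore have equal Frobenius norms, and
$$\|\operatorname{Im}G\|_F\ge1/\sqrt{2k}.$$

Choose $W$ as in (11), and put $Y'=WY$ and $Z'=WZ$. At most $n/(4b)$ blocks contribute more than $b/(2n)$ to $\Phi(Y')$. So for at least $n/(4b)$ blocks $S$, all squared singular values of $Y_S'$ lie in $[b/(2n),\,3b/(2n)]$. For each such block,
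$$\|Z_S'\|_F^2\le\frac{3b}{2n},\qquad\|\operatorname{Im}(Z_S'Z_S'^{\,*})\|_F=\|Y_S'(\operatorname{Im}G)Y_S'^{\,T}\|_F\ge\frac b{2n\sqrt{2k}}.$$
The latter matrix is antisymmetric and of size $b\times b$. Hence the block contains a pair $e$ with
$$|\omega_e(Z')|\ge\frac1{n\sqrt{2k}},\qquad\mu_e(Z')\le\frac{3b}{2n}.$$

For each of the $\binom b2$ pairs of positions within a block, form the matching that takes this pair in every block. One of these matchings contains at least $n/(2b^3)$ of the pairs just found. Set $\gamma=1/(4b^3)$, and let $(W_j,M_j)$ run over all combinations of a sample and a matching. ∎

**Proposition 13.** *For every $k$ and $\rho_0\in(0,1]$, there is a fast random matrix $U_{\rm high}$ such that $\lambda_\ell(U_{\rm high})\le D_\ell^{-2}$ for all $\ell\ge\rho_0n$. The implied constants depend only on $k$ and $\rho_0$.*

*Proof.* With the notation of Lemma 12, put $\tau=\gamma^2/(4J)$ and
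$$O_j=W_j^TR_{M_j}(\phi^{(j)})W_j,\qquad O=O_J\cdots O_1,$$
where all angles are independent and uniform on $[-\tau,\tau]$. Note that $\|O_j-I\|\le\tau$.

Fix $f\in\mathcal H_\ell$ and $Z\in\mathcal N_1$, and choose $j$ by Lemma 12. Let $Z'=W_jO_{j-1}\cdots O_1Z$. For every choice of the angles,
$$\|Z'-W_jZ\|_F\le J\tau=\gamma^2/4.$$

Both $\mu_e$ and $\omega_e$ are Hermitian forms of norm one in the two rows of $e$. By Cauchy–Schwarz,
$$\sum_{e\in M_j}\big(|\mu_e(Z')-\mu_e(W_jZ)|+|\omega_e(Z')-\omega_e(W_jZ)|\big)\le4\|Z'-W_jZ\|_F\le\gamma^2.$$
So at most $\gamma n$ pairs have either quantity changed by more than $\gamma/n$. It follows that at least $\gamma n$ pairs of $M_j$ are $\gamma$-active for $Z'$, whatever the earlier angles are.

Put $h(X)=\mathbb Ef(O_J\cdots O_{j+1}W_j^TX)$. Then $h\in\mathcal H_\ell$ and $\|h\|_{\mathcal N}\le\|f\|_{\mathcal N}$. Condition on $Z'$ and apply Lemma 11 with $\rho=\ell/n$:
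$$|\mathcal A_Of(Z)|=|\mathbb E\,h(R_{M_j}(\phi^{(j)})Z')|\le(1+c\rho)^{-\gamma n/2}\|f\|_{\mathcal N}.$$
Since $Z$ was arbitrary, Lemma 10 gives $\lambda_\ell(O)\le(1+c\rho)^{-\gamma n/4}$.

On the other hand, $D_\ell\le\binom{nk+\ell}{nk}\le(e(1+\rho))^{nk}$. The ratio $\log(1+c\rho)/\log(e(1+\rho))$ is bounded below by a positive constant for $\rho\ge\rho_0$. Hence $\lambda_\ell(O)\le D_\ell^{-c'}$ for some $c'=c'(k,\rho_0)>0$. Let $U_{\rm high}$ be the product of $\lceil2/c'\rceil$ independent copies of $O$. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** If $n$ is bounded in terms of $k$, use a Haar matrix. Otherwise, take $U_{\rm low}$ from Proposition 9, and take an independent $U_{\rm high}$ from Proposition 13 with $\rho_0=c_k$. By (5), their product is $(k,\infty)$-mixing.

Let $U$ be the product of $t=1+\lceil\log(1/\eta)/\log n\rceil$ independent copies of $U_{\rm low}U_{\rm high}$. Its cost is $O_k(n\log(n/\eta))$. Since $D_\ell\ge n$ for $\ell\ge1$, (2) gives
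$$\sum_{\ell\ge1}D_\ell\lambda_\ell(U)\le\sum_{\ell\ge1}D_\ell^{1-2t}\le n^{2-2t}\le\eta.$$
By Lemma 4,
$$\Big|\mathbb EF(UX)-\int F\,d\sigma\Big|\le\eta\int|F|\,d\sigma$$
for every polynomial $F$. By the Stone–Weierstrass theorem, the same holds for every continuous $F$. Applying it to nonnegative $F$ and using the regularity of Borel measures gives (1).

*The set-up.* We fixed at most seven random choices: two in each of the three applications of Lemma 8, and one list in Lemma 12. Given that the earlier choices succeeded, each succeeds with probability at least $0.999$. So the set-up succeeds with probability at least $0.99$. All sampling involves only signs, permutations, uniform angles and small Haar matrices, and takes polynomial time.

*The lower bound.* We use Ailon's entropy argument [Ai]. For $B\in O(n)$, put $\operatorname{Ent}(B)=-\sum_{i,j}B_{ij}^2\log_2B_{ij}^2$. In each column, a gate redistributes the squared mass of two entries between those entries. This changes the column's entropy by at most that mass. The two affected rows have total mass $2$, so a gate changes $\operatorname{Ent}$ by at most $2$. Also $\operatorname{Ent}(I)=0$.

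By (1), each column of $U$ satisfies $\mathbb E\sum_iU_{ij}^4\le2\cdot3/(n+2)\le6/n$. Two applications of Jensen's inequality give
$$\mathbb E\operatorname{Ent}(U)\ge-\sum_j\mathbb E\log_2\sum_iU_{ij}^4\ge n\log_2(n/6).$$
The expected cost is at least half of this. ∎

**Proof of Corollary 2.** If $U$ is replaced by a Haar matrix, the probability is at most $2\exp(-m(\varepsilon^2/4-\varepsilon^3/6))$ [DG]. By (1), it increases by a factor of at most $3/2$. For $N$ points, take a union bound over the normalized differences. When $m=n$, the map is an isometry. ∎

**Proof of Corollary 3.** Let $O$ be a Haar matrix and let $x,y$ be unit vectors. The vectors $u=(x+y)/2$ and $v=(x-y)/2$ are orthogonal. Given $Ou$, the vector $Ov$ is uniform on a sphere of radius $|v|$ in a subspace of dimension at least $n-1$. The function $z\mapsto f(Ou+z)-f(Ou-z)$ is odd and $2L$-Lipschitz. By (T2),
$$\|f(Ox)-f(Oy)\|_{\psi_2}\le\frac{CL|x-y|}{\sqrt n},\qquad\Big\|f(Ox)-\int f\,d\sigma\Big\|_{\psi_2}\le\frac{CL}{\sqrt n}.$$
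Both estimates involve at most two vectors, so by (1) they hold for $U$ with a larger constant. The first assertion follows from the tail bound in (T3), with $G_x=\langle g,x\rangle$, together with the second estimate at one point of $T$.

For the second assertion, take $f(v)=\sqrt{n/m}\,|P_{[m]}v|$, so that $L=\sqrt{n/m}$. We have $\int f^2\,d\sigma=1$, and $f$ has variance at most $C/m$ by (T2). Hence $|\int f\,d\sigma-1|\le C/\sqrt m$, and the first assertion applies. ∎

## 7. Remarks

**Faster Fourier transforms.** For fixed $k$ and $\eta\ge n^{-O(1)}$, the matrix $U$ consists of $O(1)$ Hadamard transforms and $O(n\log\log n)$ further gates. The proof of Lemma 8 uses only that $H_n$ is orthogonal with entries at most $\sqrt{2/n}$ in absolute value. In its last application we may therefore use the Hartley matrix, which is applied with one discrete Fourier transform and $O(n)$ further operations.

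The arithmetic cost of optimal JL is thus at most that of $O(1)$ Fourier transforms plus $O(n\log\log n)$. A recent preprint [OAI] states a bound of $O(n(\log n)^{1-10^{-13}})$ for the Fourier transform in exact complex arithmetic with unrestricted coefficients. Given that result, Corollaries 2 and 3 hold with the same bound in that model. This is consistent with the lower bound in Theorem 1, which concerns orthogonal gates.

**The set-up.** Property (1) is preserved when $U$ is multiplied on either side by an independent random orthogonal matrix. Multiplying the matrices from $r$ independent set-ups therefore reduces the probability of an unsuccessful set-up to $100^{-r}$, at $r$ times the cost. We do not know how to certify the set-up efficiently, or how to make it deterministic.

**Limitations.** The constants in the running time are very large, and we have not optimized their dependence on $k$. We prove no running-time lower bound for general JL transforms, and whether time $O(n)$ is possible remains open.
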